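\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmma}[thm]{Lemma}
\newtheorem{ppsn}[thm]{Proposition}
\newtheorem{crlre}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\newcommand{\nd}{\dim_{\rm nuc}}
\newcommand{\dr}{{\rm dr}\,}
\newcommand{\td}{{\rm td}\,}
\newcommand{\clk}{\mathcal{K}}
\newcommand{\cle}{\mathcal{E}}
\newcommand{\cld}{\mathcal{D}}
\newcommand{\prf}{\noindent{\it Proof\/}: }
\renewcommand{\qed}{\mbox{}\hfill$\Box$\vspace{1ex}}

\begin{document}
\title{Nuclear dimension and decomposition rank of type I $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nuclear dimension and decomposition rank extend covering dimension to $C^*$-algebras. For subhomogeneous algebras both can be read off from the spectrum. We prove that the nuclear dimension of every separable type I $C^*$-algebra equals the topological dimension of its spectrum. The decomposition rank is the same number if a $K$-theoretic obstruction vanishes at each irreducible representation, and is infinite otherwise. The proof glues approximations across an extension without adding colours. It also shows that the nuclear dimension of an extension with type I quotient is the maximum of those of the ideal and the quotient.
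\end{abstract}

{\bf AMS Subject Classification No.:} 46L05, 46L85, 19K33

\section{Introduction}
The decomposition rank of Kirchberg \& Winter (\cite{KW}) and the nuclear dimension of Winter \& Zacharias (\cite{WZ}) are the notions of dimension used in the classification of nuclear $C^*$-algebras. For a separable continuous trace algebra, both equal the covering dimension of the spectrum. Winter (\cite{Win}) extended this computation to subhomogeneous algebras. Brown \& Pedersen (\cite{BP}) defined a topological dimension for the spectrum of any type I algebra, and Thiel (\cite{Th}) compared it with other dimension theories.

A type I algebra is assembled from continuous trace algebras by extensions. For an ideal $I$ of $E$, it was shown in \cite{WZ} that
\[
\max\{\nd I,\nd E/I\}\le\nd E\le \nd I+\nd E/I+1 .
\]
The upper bound grows along a composition series and says nothing about infinite ones. The decomposition rank admits no such bound, since it is infinite for the Toeplitz algebra. This leaves three questions.
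\begin{enumerate}
\item Is the lower bound above always attained?
\item Is the nuclear dimension of a type I algebra equal to its topological dimension?
\item Which type I algebras have finite decomposition rank, and what is its value?
\end{enumerate}
The first goes back to \cite{WZ}; see also \cite{STW}. For separable algebras we answer the second and third completely. We answer the first when the quotient is of type I and the ideal is arbitrary.

The closest earlier results known to us concern commutative quotients. Brake \& Winter (\cite{BW}) proved that the Toeplitz algebra has nuclear dimension one. Gardner \& Tikuisis (\cite{GT}) treated extensions of commutative algebras by the compact operators, and Evington, Ng, Sims \& White (\cite{ENSW}) treated their extensions by stable Kirchberg algebras. These are special cases of Corollary \ref{ext}. The results of \cite{Ea} and \cite{Ev} have purely infinite quotients and are not covered here. For the decomposition rank, the maximum formula was proved in \cite{KW} when the ideal has a quasicentral approximate unit of projections. For $C^*$-algebras of nilpotent Lie groups, Belti\c t\u a \& Belti\c t\u a (\cite{BB}) gave lower and upper estimates of the nuclear dimension.

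Our setting resembles that of Saurabh's work on quantum quaternion spheres (\cite{Sau}). He writes the algebra as a tower of extensions by $C(Y)\otimes\clk$, evaluates each Busby invariant at the points of $Y$, and lets a $K$-theory class determine the middle algebra. We study dimension in place of isomorphism type. The classification theorem of \cite{PPV} used there needs homogeneous extensions. Our main tool is a gluing lemma (Lemma \ref{glue}). The lemma cuts a very fine approximation of the ideal in two and attaches one part to a coarser approximation of the quotient. This imitates the saturated unions of Bell \& Dranishnikov (\cite{BD}). The cut is made with Lin's theorem on almost commuting matrices, whose use for nuclear dimension is due to \cite{BW}. We then construct approximations for a single layer of the tower from its fibres, and finish by transfinite induction. It turns out that the Busby invariants have no effect on the nuclear dimension, and affect the decomposition rank only through their classes in the fibres.

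We fix some notation. Ideals are closed and two-sided, and $\clk$ denotes the compact operators. The abbreviation c.p.c.\ stands for completely positive and contractive, and order zero maps are understood to be c.p.c. We write $A_\infty=\ell^\infty(A)/c_0(A)$ and regard $A$ as the subalgebra of constant sequences. Spectral projections $1_X(h)$ are taken in the bidual. Apart from sequence algebras and biduals, the $C^*$-algebras under study are separable.

\section{Approximations of $C^*$-algebra extensions}
A c.p.c.\ map has order zero if it preserves orthogonality of positive elements. We use two facts about such maps.
\begin{itemize}
\item[(O1)] (\cite{WZ0}) Let $\phi:A\to B$ have order zero, with $A$ unital. Then $\phi=\phi(1)\hat\phi$, where $\hat\phi:A\to B^{**}$ is a $*$-homomorphism commuting with $\phi(1)$, and $\hat\phi(1)$ is the support of $\phi(1)$. For $f\in C_0(0,1]$ with $0\le f\le1$, the map $f(\phi)=f(\phi(1))\hat\phi$ has order zero and takes values in $C^*(\phi(A))$. A c.p.c.\ map has order zero if and only if $\phi(x)\phi(y)=\phi(1)\phi(xy)$ for all $x,y$.
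\item[(O2)] (\cite{Lor}, \cite{KW}) Order zero maps defined on finite dimensional algebras lift to order zero maps along surjections.
\end{itemize}
One has $\nd A\le n$ if the identity of $A$ is a point-norm limit of maps $\sum_{j=0}^n\phi_j\psi_j$, where $\psi_j:A\to F_j$ is c.p.c., $F_j$ is finite dimensional and $\phi_j:F_j\to A$ has order zero. The index $j$ is called a colour. If one can also arrange $\|\sum_j\phi_j(1)\|\le1$, then $\dr A\le n$. Neither invariant increases on passing to quotients, hereditary subalgebras or inductive limits. Both are unchanged by adjoining a unit, and both equal $\dim Y$ for $C_0(Y)$ (see \cite{KW}, \cite{WZ}).

We need a version of these approximations for an ideal inside a larger algebra. In the rest of this section $A$ is unital.

\begin{dfn}\label{system}
An {\it $n$-system} for an ideal $I$ in $A$ consists of finite dimensional algebras $F_j^m$, c.p.c.\ maps $\psi_j^m:A\to F_j^m$ and order zero maps $\phi_j^m:F_j^m\to I$, for $0\le j\le n$ and $m\in\mathbb N$, such that the elements $h_j^m=\phi_j^m\psi_j^m(1)$ satisfy
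\begin{itemize}
\item[(i)] $\|\phi_j^m\psi_j^m(a)-ah_j^m\|\to0$ for all $a\in A$ and all $j$;
\item[(ii)] $\limsup_m\|\sum_jh_j^m\|\le1$, and $\|\sum_jh_j^mb-b\|\to0$ for all $b\in I$.
\end{itemize}
The system is {\it unital} if every $\psi_j^m$ is unital. We allow $F_j^m=0$.
\end{dfn}

By separability, a system exists as soon as (i) and (ii) can be met on given finite sets up to a given error. Hence, if each ideal in an increasing family has a (unital) $n$-system in $A$, so does the closure of their union.

A system induces a c.p.c.\ map and an order zero map
\[
\Psi_j:A\to \prod_mF_j^m\Big/\bigoplus_mF_j^m,\qquad \Phi_j:\prod_mF_j^m\Big/\bigoplus_mF_j^m\to I_\infty .
\]
Put $e_j=\Phi_j\Psi_j(1)$ and $u=\sum_je_j$. Condition (i) says that $\Phi_j\Psi_j(a)=ae_j$. Taking adjoints shows that $e_j$ commutes with $A$. Condition (ii) says that $0\le u\le1$ and $(1-u)I=0$. In particular,
\begin{equation}\label{quot}
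\|(1-u)c\|\le\|c+I\|\qquad(c\in A).
\end{equation}
The next two propositions adapt arguments of \cite{KW} and \cite{WZ}.

\begin{ppsn}\label{compare}
An ideal $I$ has an $n$-system in $A$ if and only if $\nd I\le n$. If it has a unital $n$-system, then $\dr I\le n$. If $\dr A\le n$, then $A$ has a unital $n$-system in itself.
\end{ppsn}
\prf Restricting the maps $\psi_j^m$ to $I$ gives $\nd I\le n$. In the unital case $\sum_j\phi_j^m(1)=\sum_jh_j^m$, so rescaling gives $\dr I\le n$.

Suppose $\nd I\le n$, and let $(u_m)$ be an approximate unit of $I$ that is quasicentral in $A$. Compose $a\mapsto u_m^{1/2}au_m^{1/2}$ with a sufficiently good approximation of $I$. The resulting maps satisfy $\sum_j\Phi_j\Psi_j(a)=ua$, where $u$ is the class of $(u_m)$. This gives (ii). It also shows that $\Phi_j\Psi_j$ is dominated, as a completely positive map, by the inclusion $A\to A_\infty$. By Arveson's Radon--Nikodym theorem (\cite[Theorem 1.4.2]{Arv}), such a map is multiplication by an operator commuting with $A$. This gives (i).

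If $\dr A\le n$, the maps $\psi_j^m$ can be chosen asymptotically multiplicative (\cite[Proposition 5.1]{KW}). Then $\psi_j^m(1)$ is close to a projection. Compressing by that projection and normalizing makes $\psi_j^m$ unital. The previous argument now applies with $u=1$. \qed

\begin{ppsn}\label{normal}
If $I$ has a (unital) $n$-system in $A$, then it has one for which every $\Psi_j$ has order zero.
\end{ppsn}
\prf Let $A_0$ be a countable dense subset of $A$ closed under products and adjoints. Let $\epsilon_m(a)$ be the largest of the norms in (i). Choose positive numbers $\eta_m\to0$ with $\epsilon_m(a)/\eta_m^2\to0$ for all $a\in A_0$. We suppress $j$ and $m$ on the maps.

Delete from $F$ each simple summand on which $\phi$ has norm less than $\eta_m$. This changes $\phi\psi$ by at most $\eta_m$. It does not increase $\epsilon_m(a)$, because the error is multiplied on the right by $\hat\phi(c)$, where $c$ is the unit of the remaining summands. Now $\|\phi(1)\phi(x)\|\ge\eta_m^2\|x\|$ for all $x\in F$.

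For $a,b\in A_0$, both $\phi\psi(a)\,\phi\psi(b)$ and $\phi\psi(1)\,\phi\psi(ab)$ lie within $o(\eta_m^2)$ of $ab\,(\phi\psi(1))^2$. Their difference is $\phi(1)\phi\big(\psi(a)\psi(b)-\psi(1)\psi(ab)\big)$. Hence $\Psi_j(a)\Psi_j(b)=\Psi_j(1)\Psi_j(ab)$, and (O1) applies. \qed

\subsection{The ideals $I$, $J/I$ and $J$}
Our aim is to combine systems for $I$ and $J/I$ into a system for $J$ with the same number of colours. Lin's theorem (\cite{Lin}) states that for each $\epsilon>0$ there is $\delta>0$, independent of the size of the matrices, such that two self-adjoint contractive matrices with commutator of norm less than $\delta$ are within $\epsilon$ of a commuting self-adjoint pair. Consequently, if the $C_m$ are finite dimensional, two commuting self-adjoint elements of $\prod C_m/\bigoplus C_m$ have commuting self-adjoint lifts.

\begin{ppsn}\label{cut}
Let $\cld=\prod D_m/\bigoplus D_m$, where the $D_m$ are finite dimensional. Let $F$ be finite dimensional, let $\theta:F\to\cld$ have order zero, and let $w\in\cld$ be a self-adjoint element commuting with $\theta(F)$. For $0<\delta<1$ there is a projection $Q\in\cld$ that commutes with $w$ and $\theta(F)$ and satisfies
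\[
\theta(1)Q\ge\delta Q,\qquad \theta(1)(1-Q)\le\delta(1-Q).
\]
\end{ppsn}
\prf Put $v=\theta(1)$. Lift $\theta$ to order zero maps $\theta_m:F\to D_m$, and set $P_m=1_{[\delta/4,1]}(\theta_m(1))$. Then $\rho_m=P_m\hat\theta_m$ is a unital $*$-homomorphism $F\to P_mD_mP_m$. Let $C_m$ be the commutant of its range in $P_mD_mP_m$. Write $P$ and $\rho$ for the induced objects in $\cld$.

Choose a continuous $f:[0,1]\to[0,1]$ equal to $0$ on $[0,\delta/4]$ and to $1$ on $[\delta/2,1]$. The self-adjoint elements $x=f(v)v$ and $y=f(v)w$ commute and lie in $P\cld P$. They commute with $\rho(F)$, because $\rho(z)f(v)=f(\theta)(z)$ belongs to $C^*(\theta(F))$. Averaging representatives over the unitary group of $F$ shows that $x,y\in\prod C_m/\bigoplus C_m$. Take commuting self-adjoint lifts $x_m,y_m\in C_m$, and let $Q$ be the class of $(1_{[\delta,\infty)}(x_m))$.

Then $Q$ commutes with $x$, $y$ and $\rho(F)$, and
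\[
Q\le1_{[\delta,1]}(x)=1_{[\delta,1]}(v),\qquad 1-Q\le1_{[0,\delta]}(x)=1_{[0,\delta]}(v).
\]
So $f(v)Q=Q$. The elements $wQ=yQ$ and $vQ=xQ$ are therefore self-adjoint, which means that $Q$ commutes with $w$ and $v$. Since $Q\le P$ and $\theta(z)P=P\theta(z)=\rho(z)v$, it also commutes with $\theta(F)$. The two inequalities follow from the display. \qed

\begin{lmma}\label{glue}
Let $I\subset J$ be ideals of $A$. Suppose that $I$ has an $n$-system in $A$ and that $J/I$ has a unital $n$-system in $A/I$. Then $J$ has an $n$-system in $A$. It can be taken unital if the system for $I$ is unital.
\end{lmma}
\prf Fix finite sets of contractions $S=S^*\subset A$ and $S'\subset J$, and let $0<\eta<1$. We shall meet the conditions of Definition \ref{system} on $S$ and $S'$ with errors at most $(3n+6)\eta$.

Let $(D_j^m,\Psi_j^m,\Phi_j^m)$ be a system for $I$ as in Proposition \ref{normal}. Put $\cld_j=\prod_m D_j^m/\bigoplus_m D_j^m$, and let $\Psi_j,\Phi_j,e_j,u$ be the induced objects.

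\medskip\noindent{\bf Step 1: Lifting from the quotient.}
There are finite dimensional algebras $F_j$, unital c.p.c.\ maps $\psi_j:A\to F_j$ and order zero maps $\phi_j:F_j\to J$ such that, with $h_j=\phi_j(1)$ and $s=\sum_jh_j$,
\begin{equation}\label{outer}
\|\phi_j\psi_j(a)-ah_j\|<\eta^3,\qquad \|s+I\|<1+\eta,\qquad\|sb-b+I\|<\eta
\end{equation}
for $a\in S$ and $b\in S'$.

To see this, lift a late term of the system for $J/I$ by (O2). All three inequalities then hold modulo $I$. The maps $(1-u)\phi_j:F_j\to J_\infty$ have order zero, and by (\ref{quot}) they satisfy the first inequality in $A_\infty$. Represent them by sequences of order zero maps into $J$. Modulo $I$ these sequences converge to the original maps, so their late terms satisfy (\ref{outer}).

We now fix a colour $j$ and drop it from the notation. Put
\[
g(t)=\min\{t/\eta^2,1\},\qquad\kappa=g(\phi),\qquad k=g(h),\qquad h'=(h-\eta)_+ .
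\]
Then $kh'=h'$. Since $g(t)/t\le\eta^{-2}$, the first inequality of (\ref{outer}) gives
\begin{equation}\label{chart}
\|\kappa\psi(a)-ak\|\le\eta\qquad(a\in S).
\end{equation}

\medskip\noindent{\bf Step 2: Cutting the approximation of the ideal.}
Put $w=\Psi(1)$, and write $\hat a=\hat\Psi(a)$, so that $\Psi(a)=w\hat a$. For $a\in A$ and $z\in\cld$ we have $\Phi(\Psi(a)z)=\Phi\Psi(a)\hat\Phi(z)=a\Phi(w)\hat\Phi(z)$. This and its adjoint give
\begin{equation}\label{module}
\Phi(\Psi(a)z)=a\Phi(wz),\qquad\Phi(z\Psi(a))=\Phi(zw)a .
\end{equation}
Apply Proposition \ref{cut} to $\theta=\Psi\phi$, to $w$ and to $\delta=\eta^2$. The projection $Q$ commutes with $w$ and with $w\hat c$ for $c\in\phi(F)$. As $\hat c$ is supported under the support of $w$, it follows that $Q$ commutes with $\hat c$. The same then holds for all $c\in C^*(\phi(F))$.

From $w\hat hQ\ge\eta^2Q$ we get $\hat hQ\ge\eta^2Q$, and hence $\hat kQ=Q$. For $a\in S$, the element $\Psi(a)Q=\Psi(ak)Q$ is within $\eta$ of $\Psi(\kappa\psi(a))Q$ by (\ref{chart}). Since $\Psi(\kappa\psi(a))$ commutes with $Q$ and $S=S^*$, we obtain
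\begin{equation}\label{comm}
\|Q\Psi(a)(1-Q)\|\le\eta\qquad(a\in S).
\end{equation}

Represent $Q$ by projections $Q_m$. Put
\[
R_m=1_{[\eta,1]}\big((1-Q_m)\Psi^m(1)(1-Q_m)\big),
\]
and let $R\in\cld$ be the class of $(R_m)$. Then $R\le1-Q$, $R$ commutes with $w$, and
\begin{equation}\label{R}
wR\ge\eta R,\qquad\|(1-Q-R)w\|\le\eta .
\end{equation}
The elements $w$, $\hat h$ and $Q$ commute. On the projection $(1-Q)1_{[\eta,1]}(w)$ we have $w\hat h\le\eta^2$, and so $\hat h\le\eta$. This projection dominates $R$, whence $\Psi(h')R=0$. Write $R=wz$ with $z\in R\cld R$. By (\ref{module}),
\begin{equation}\label{orth}
h'\Phi(R)=\Phi(\Psi(h')z)=0 .
\end{equation}

\medskip\noindent{\bf Step 3: Attaching the part under $Q$.}
Define
\[
d=(1-u)h'+\Phi(wQ)\in J_\infty .
\]
We have $0\le d\le(1-u)+e\le1$. By (\ref{module}), $\Phi(wQ)$ commutes with $C^*(\phi(F))$, and $k\Phi(wQ)=\Phi(w\hat kQ)=\Phi(wQ)$. So $d$ commutes with $\kappa(F)$, and $kd=d$. Thus
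\[
\chi:F\to J_\infty,\qquad\chi(x)=d\kappa(x),
\]
has order zero and $\chi(1)=d$. Moreover $d\,\Phi(R)=0$, by (\ref{orth}) and because $QR=0$.

The new approximation in this colour sends $a$ to $(\psi(a),R\Psi(a)R)$ and then applies $\chi+\Phi$. It sends $1$ to $H=d+\Phi(wR)$. For $a\in S$, (\ref{chart}) gives
\[
\|\chi\psi(a)-ad\|=\|(\kappa\psi(a)-ak)d\|\le\eta .
\]
Splitting $1-R$ as $Q+(1-Q-R)$ and using (\ref{module}), (\ref{comm}) and (\ref{R}), we get
\[
\|\Phi(R\Psi(a)R)-a\Phi(wR)\|\le\|(1-R)\Psi(a)R\|\le2\eta .
\]
Hence (i) holds with error at most $3\eta$.

We restore the colours to check (ii). By (\ref{R}), $H_j$ is within $2\eta$ of $(1-u)h_j+e_j$. So $\sum_jH_j$ is within $2(n+1)\eta$ of the positive element
\[
(1-u)s+u=1+(1-u)(s-1).
\]
By (\ref{quot}) and (\ref{outer}), $\|(1-u)(s-1)_+\|<\eta$ and $\|(1-u)(s-1)b\|<\eta$ for $b\in S'$. Hence (ii) holds with error at most $(2n+3)\eta$.

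\medskip\noindent{\bf Step 4: Returning to $J$.}
Fix a colour again. Let $\Lambda^m$ be the restriction of $\Phi^m$ to $R_mD^mR_m$, and put $b_m=\Lambda^m(R_m)$. Let $N_m$ be the two-sided annihilator of $(b_m-\eta)_+$ in $J$.

Choose a continuous $f$ with $f(0)=1$ and $f=0$ on $[\eta,1]$. Since $d\,\Phi(R)=0$, we have $\chi(x)=f(\Phi(R))\chi(x)f(\Phi(R))$. Therefore $\chi$ takes values in $\prod N_m/\bigoplus N_m$, and by (O2) it lifts to order zero maps $\chi^m:F\to N_m$. The map
\[
F\oplus R_mD^mR_m\to J,\qquad(x,z)\mapsto\chi^m(x)+(\Lambda^m-\eta)_+(z),
\]
is a sum of two order zero maps with orthogonal ranges, so it has order zero. Pair it with the c.p.c.\ map $a\mapsto(\psi(a),R_m\Psi^m(a)R_m)$, which is unital if $\Psi^m$ is unital.

Replacing $\Lambda^m$ by $(\Lambda^m-\eta)_+$ adds at most $2\eta$ to the error in (i) and $(n+1)\eta$ to the error in (ii). For large $m$, all errors are therefore at most $(3n+6)\eta$. \qed

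\begin{crlre}\label{ext}
For every ideal $I$ of a separable $C^*$-algebra $E$,
\[
\nd E\le\max\{\nd I,\ \dr (E/I)\}.
\]
\end{crlre}
\prf Adjoin a unit to $E$, and apply Proposition \ref{compare} and Lemma \ref{glue} with $J=A$. \qed

\section{Extensions by $\clk(\cle)$}
In this section we treat one layer of the tower. Let $Y$ be a second countable locally compact Hausdorff space and $\cle$ a countably generated full Hilbert $C_0(Y)$-module. The algebra $\clk(\cle)$ has spectrum $Y$, and the basic example is $C_0(Y)\otimes\clk$.

If $\clk(\cle)$ is an ideal of $A$, then $A$ acts on $\cle$. This gives an irreducible representation $\sigma_y$ of $A$ on each fibre $\cle_y$. Modulo compact operators, $\sigma_y$ is the Busby invariant evaluated at $y$.

A representation $\sigma$ of $A$ is called quasidiagonal if there are finite rank projections $P_k$ increasing strongly to $1$ with $\|[P_k,\sigma(a)]\|\to0$ for all $a\in A$.

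\begin{lmma}\label{layer}
Let $I=\clk(\cle)$ be an ideal of a unital $C^*$-algebra $A$, with $\dim Y\le n$. If every $\sigma_y$ is quasidiagonal, then $I$ has a unital $n$-system in $A$. In particular $\dr\clk(\cle)\le\dim Y$.
\end{lmma}
\prf Fix finite sets $S\subset A$ and $S'\subset I$, and let $\epsilon>0$. Choose a compact $C\subset Y$ such that $\|\sigma_z(b)\|<\epsilon$ for $z\notin C$ and $b\in S'$.

Let $y\in C$. The operators $\sigma_y(b)$ are compact. So there is a projection $p$ on $\cle_y$, of finite rank $r$, with $\|[p,\sigma_y(a)]\|<\epsilon$ and $\|(1-p)\sigma_y(b)\|<\epsilon$ for $a\in S$ and $b\in S'$. Extend an orthonormal basis of its range to elements of $\cle$ that are orthonormal near $y$. They define isometries $V_z:\mathbb C^r\to\cle_z$ for $z$ near $y$. Put $\psi_y(a)=V_y^*\sigma_y(a)V_y$. This is a unital c.p.c.\ map into $M_r$. The inequalities
\begin{equation}\label{local}
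\|\sigma_z(a)V_z-V_z\psi_y(a)\|<\epsilon,\qquad\|(1-V_zV_z^*)\sigma_z(b)\|<\epsilon
\end{equation}
hold at $z=y$. Their left sides are continuous in $z$: the first is computed from the Gram matrix of $r$ elements of $\cle$, and the second is the fibre norm of an element of $I$. Hence (\ref{local}) holds on a neighbourhood $U_y$ of $y$.

Since $\dim Y\le n$, there are finitely many nonnegative functions $f_i\in C_c(Y)$ with the following properties (see \cite{KW}). Each is supported in some $U_{y_i}$. Their sum is at most $1$, and equals $1$ on $C$. They fall into classes $L_0,\dots,L_n$, and the functions in one class are pairwise orthogonal. Write $r_i$ and $V^i_z$ for the data chosen at $y_i$, and set
\[
F_j=\bigoplus_{i\in L_j}M_{r_i},\qquad\psi_j=\bigoplus_{i\in L_j}\psi_{y_i},\qquad
\phi_j((x_i))(z)=\sum_{i\in L_j}f_i(z)V_z^ix_iV_z^{i*}.
\]
Each $\psi_j$ is unital and each $\phi_j:F_j\to I$ has order zero. The first inequality of (\ref{local}) gives (i) with error $\epsilon$. The element $h=\sum_j\phi_j(1)$ is a contraction, and for $b\in S'$,
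\[
\|\sigma_z(b-hb)\|\le\Big(1-\sum_if_i(z)\Big)\|\sigma_z(b)\|+\sum_if_i(z)\|(1-V_z^iV_z^{i*})\sigma_z(b)\|\le\epsilon .
\]
This gives (ii). For the last assertion, take $A$ to be the unitization of $I$ and use Proposition \ref{compare}. \qed

For type I algebras, the hypothesis on the fibres can be tested in $K$-theory. We quote two results.
\begin{itemize}
\item[(Q1)] (\cite{Br}, \cite{Sch}) Let $\clk\subset D$ be a separable $C^*$-algebra of operators such that $D/\clk$ is nuclear, quasidiagonal and in the bootstrap class. The identity representation of $D$ is quasidiagonal if and only if $K_0(\clk)\to K_0(D)$ is injective and its range is a pure subgroup.
\item[(Q2)] (\cite{Sp}) A separable type I algebra all of whose quotients are stably finite embeds in an AF algebra. In particular it is quasidiagonal.
\end{itemize}
The condition in (Q1) says that the index map of the extension vanishes and that its class in ${\rm Ext}(K_0(D/\clk),\mathbb Z)$ is pure.

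\begin{ppsn}\label{Ktheory}
For a separable type I algebra $A$, the following are equivalent.
\begin{itemize}
\item[(a)] Every irreducible representation of $A$ is quasidiagonal.
\item[(b)] For every infinite dimensional irreducible representation $\sigma$, the map $K_0(\clk)\to K_0(\sigma(A))$ is injective with pure range.
\end{itemize}
\end{ppsn}
\prf Type I algebras are nuclear and lie in the bootstrap class. By (Q1), it suffices to show that either condition makes all quotients of $A$ quasidiagonal. Under (a), each quotient has a separating family of quasidiagonal representations, so this is clear.

Assume (b). By (Q2), it is enough to prove that each quotient $B$ is stably finite. Suppose that $v$ is a proper isometry in a matrix algebra over the unitization of $B$, and put $p=1-vv^*\in M_l(B)$. The unital type I algebra $pM_l(B)p$ has a finite dimensional irreducible representation. Extending it, we find an irreducible representation $\sigma$ of $B$ in which $p$ has finite nonzero rank. It is infinite dimensional, because $\sigma(v)$ is a proper isometry. The class of $\sigma(p)$ is nonzero in $K_0(\clk)$ and zero in $K_0(\sigma(A))$. This contradicts (b). \qed

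\section{Type I $C^*$-algebras}
We recall the structure of type I algebras and then run the induction.

\begin{dfn}[\cite{BP}]
The {\it topological dimension} $\td A$ of a separable type I algebra $A$ is the supremum of the covering dimensions of the locally closed Hausdorff subsets of its spectrum.
\end{dfn}

Every nonzero quotient $B$ of $A$ contains a nonzero positive element $x$ such that $\overline{xBx}$ is commutative (\cite[Chapter 6]{Ped}). Write $\overline{xBx}=C_0(Y)$. The ideal generated by $x$ is then $\clk(\cle)$, with $\cle=\overline{Bx}$. Transfinite recursion gives a composition series $(I_\alpha)$ of $A$, of countable length, with
\begin{equation}\label{series}
I_0=0,\qquad I_{\alpha+1}/I_\alpha\cong\clk(\cle_\alpha),\qquad I_\lambda=\overline{\textstyle\bigcup_{\alpha<\lambda}I_\alpha}\ \ \text{for limit }\lambda ,
\end{equation}
where $\cle_\alpha$ is a module over $C_0(Y_\alpha)$.

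The sets $Y_\alpha$ partition the spectrum and are locally closed. If $Z$ is a locally closed Hausdorff subset of the spectrum, then $Z$ is metrizable and the sets $Z\cap Y_\alpha$ are $\sigma$-compact. The countable sum theorem gives $\dim Z\le\sup_\alpha\dim Y_\alpha$. Also, each $C_0(Y_\alpha)$ is a hereditary subalgebra of a quotient of $A$. We thus have the known relations
\begin{equation}\label{lower}
\td A=\sup_\alpha\dim Y_\alpha\le\nd A\le\dr A .
\end{equation}

\begin{lmma}\label{top}
Let $I$ be an ideal of a separable $C^*$-algebra $E$ such that $E/I$ is of type I. Then
\[
\nd E=\max\{\nd I,\ \td (E/I)\}.
\]
\end{lmma}
\prf Call the right side $n$. By (\ref{lower}), $\nd E\ge n$, and we may assume $n<\infty$. Take a series (\ref{series}) for $E/I$, and let $E_\alpha$ be the preimages of its terms in $E$. We show by induction that $\nd E_\alpha\le n$.

This holds for $E_0=I$. By Lemma \ref{layer}, $\dr(E_{\alpha+1}/E_\alpha)\le n$, so Corollary \ref{ext} takes us from $\alpha$ to $\alpha+1$. At a limit ordinal, $E_\alpha$ is the inductive limit of the earlier terms. \qed

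\begin{lmma}\label{bottom}
Let $I$ be a type I ideal of a separable $C^*$-algebra $E$. If every irreducible representation of $E$ that does not vanish on $I$ is quasidiagonal, then
\[
\dr E=\max\{\td I,\ \dr (E/I)\}.
\]
Otherwise $\dr E=\infty$.
\end{lmma}
\prf Every representation of a separable algebra of finite decomposition rank is quasidiagonal (\cite[Theorem 5.3]{KW}). This proves the last assertion.

For the formula, call the right side $n$. By (\ref{lower}), $\dr E\ge n$. We may assume that $n<\infty$ and that $E$ is unital. Take a series (\ref{series}) for $I$. Its terms are ideals of $E$. We show by induction that each $I_\alpha$ has a unital $n$-system in $E$.

This is trivial for $I_0$, and it passes to limit ordinals by the observation after Definition \ref{system}. The representations of $E/I_\alpha$ on the fibres of $\cle_\alpha$ are irreducible and nonzero on $I$, so they are quasidiagonal. By Lemma \ref{layer}, $I_{\alpha+1}/I_\alpha$ has a unital $n$-system in $E/I_\alpha$. Lemma \ref{glue} now gives one for $I_{\alpha+1}$ in $E$.

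Thus $I$ has a unital $n$-system in $E$. By Proposition \ref{compare}, $E/I$ has one in itself. A last application of Lemma \ref{glue}, with $J=E$, gives $\dr E\le n$. \qed

We can now answer the questions of the introduction.

\begin{thm}\label{main}
Let $A$ be a separable type I $C^*$-algebra.
\begin{enumerate}
\item $\nd A=\td A$.
\item If $K_0(\clk)\to K_0(\sigma(A))$ is injective with pure range for every infinite dimensional irreducible representation $\sigma$, then $\dr A=\td A$. Otherwise $\dr A=\infty$.
\item For every extension $0\to I\to E\to A\to0$ with $I$ separable,
\[
\nd E=\max\{\nd I,\ \nd A\}.
\]
\end{enumerate}
\end{thm}
\prf Lemma \ref{top} with the zero ideal gives the first statement, and the same lemma then gives the third. The second is Lemma \ref{bottom} with $E=I=A$, combined with Proposition \ref{Ktheory}. \qed

\begin{crlre}
\begin{enumerate}
\item If $A$ is separable and liminal, then $\dr A=\nd A=\td A$. This applies to $C^*(G)$ for every simply connected nilpotent Lie group $G$. For the Heisenberg group of dimension $2k+1$ the common value is $2k$.
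\item Let $G$ be a simply connected semisimple compact Lie group, $H$ a closed Poisson--Lie subgroup for the standard structure, and $0<q<1$. Then
\[
\nd C(G_q/H_q)={\rm rank}\,G-{\rm rank}\,H .
\]
In particular, the odd dimensional quantum spheres and the quantum quaternion spheres have nuclear dimension one.
\item For separable type I algebras, $\nd(A\otimes B)\le\nd A+\nd B$. The $k$-th tensor power of the Toeplitz algebra has nuclear dimension $k$.
\end{enumerate}
\end{crlre}
\prf (1) A representation by compact operators is quasidiagonal. The spectrum of the Heisenberg group is the union of the locally closed sets $\mathbb R\setminus\{0\}$ and $\mathbb R^{2k}$.

(2) Let $T$ be the maximal torus of $G$. By \cite{NT}, $C(G_q/H_q)$ has a finite composition series whose subquotients are finite sums of algebras $C(T/(T\cap H))\otimes\clk(\mathcal H)$, for various Hilbert spaces $\mathcal H$. The torus $T/(T\cap H)$ has dimension ${\rm rank}\,G-{\rm rank}\,H$.

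(3) Series (\ref{series}) for $A$ and $B$ give one for $A\otimes B$ with spaces $Y_\alpha\times Y'_\beta$, and $\dim(Y_\alpha\times Y'_\beta)\le\dim Y_\alpha+\dim Y'_\beta$. The tensor power of the Toeplitz algebra has $C(\mathbb T^k)$ as a quotient, which gives the matching lower bound. \qed

\begin{rmrk}
Purity cannot be dropped from Theorem \ref{main}. Consider the nontrivial essential extension of $C(\mathbb{RP}^2)$ by $\clk$. Its index map vanishes, but its class in ${\rm Ext}(\mathbb Z\oplus\mathbb Z/2,\mathbb Z)$ is nonzero and hence not pure. Its nuclear dimension is $2$ and its decomposition rank is infinite.

We do not settle the first question of the introduction for arbitrary quotients. The proof of Lemma \ref{top} works whenever the quotient has a composition series whose subquotients have decomposition rank at most its nuclear dimension. It does not work for purely infinite quotients, because the estimate (\ref{chart}) requires the maps $\psi_j$ to be unital.
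\end{rmrk}

\end{document}
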